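\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\stname}{}
\newtheorem*{stinner}{\stname}
\newenvironment{statement}[1]{\renewcommand{\stname}{#1}\begin{stinner}}{\end{stinner}}
\title{On the rationality of moduli spaces of pointed curves of genus twelve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Pointed curve, Moduli space, Rationality}
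\subjclass[2020]{14H10, 14H45, 14E08, 14M06}

\begin{document}

\begin{abstract}
We prove that the moduli space $\M_{12,n}$ of complex curves of genus $12$ with $n$ ordered marked points is rational for $1\le n\le 8$. In particular the universal curve of genus $12$ is a rational variety. Since $\M_{12,n}$ is of general type for $n\ge10$, the only positive value of $n$ left open is $n=9$. The proof rests on a parametrization, by linear algebra, of curves of degree $17$ in $\PP^6$.
\end{abstract}

\maketitle

\section{Introduction and notation}

A unirational parametrization of a moduli space of curves writes down the general curve in terms of free parameters. A rational parametrization does so without repetitions, and is much harder to find. The space $\M_g$ is unirational for $g\le14$ (see [Ve] and the references there), but the classical rationality theorems stop at genus $6$. Stable rationality for $g\le10$ was obtained only recently, by R\'ios Ortiz [RO].

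The corresponding problem for pointed curves was taken up by Casnati and Fontanari [C--F]. They proved that $\M_{g,n}$ is rational for $g=2,3,4,5$ and $1\le n\le12,14,15,12$ respectively, and they asked whether the known unirationality results can be turned into rationality results in higher genus as well. The case $g=6$, $1\le n\le 8$ is in [B--C--F]. To the best of our knowledge, no space $\M_{g,n}$ with $g\ge12$ has been shown to be rational, or even stably rational. Our result is the following.

\begin{statement}{Main Theorem}
The moduli space $\M_{12,n}$ is rational for $1\le n\le8$.
\end{statement}

Let us compare this with what was known in genus $12$. The space $\M_{12,n}$ was proved to be unirational for $n=0$ by Sernesi [Se], for $n=1$ in [B--C--F], and for $n\le4$ by Keneshlou and Tanturri [K--T]. It was proved to be uniruled for $n\le5$ by Benzo [Be] and for $n=6,7$ by Agostini and Barros [A--B]. Thus for $5\le n\le8$ even unirationality is new, and for $n=8$ so is the negativity of the Kodaira dimension. In the other direction, Kad{\i}k\"oyl\"u [Ka] deduced from divisor classes of Farkas and Verra that $\M_{12,n}$ is of general type for $n\ge10$. Hence our upper bound misses the optimal one by at most one.

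Our starting point is a linkage found by Verra [Ve]. If $D$ is a general effective divisor of degree $5$ on a general curve $C$ of genus $12$, then $|K_C-D|$ embeds $C$ in $\PP^6$, where five quadrics link it to a curve $C'$ of genus $9$ and degree $15$. This gives the unirationality of $\M_{12,5}/S_5$. It does not order the points of $D$, and the parametrization of the curves $C'$ used in [Ve] is far from birational.

The new step is a birational parametrization which keeps track of $D$. Let $M$ be Mukai's rank $3$ bundle on $C'$ and let $N=\Hom(M,\OO_{C'}(1))$, a space of dimension $5$. The symplectic form on $H^0(M)$ maps $\bigwedge^2N$ onto the six quadrics through $C'$, and the kernel cuts out a copy of $D$ on $\Gr(2,N)$. We run this backwards: we fix $D\subseteq\Gr(2,N)$ and recover $\PP^6$ and the quadrics from isotropic subspaces chosen freely at four of the five points of $D$. The points of $D$ are allowed to collide, which gives the cases $n\le5$ (Sections 2 and 3). Three more points can then be imposed by solving linear equations (Section 4). No computer calculation is used.

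Besides Verra's linkage and Mukai's theorem on curves of genus $9$ [Mk], two earlier ideas enter. The rank $2$ sheaves of Section 2.3 are a version of those constructed by Iliev and Ranestad [I--R] on singular hyperplane sections of the Lagrangian Grassmannian. The realization of schemes of length $5$ as linear sections of $\Gr(2,5)$ is the one which underlies the parametrization of quintic algebras in [W--Y] and [Bh].

The method needs at least one marked point, and the linear system of Section 4 becomes overdetermined for $n=9$. So we do not answer the following.

\begin{statement}{Main Question}
Is $\M_{12}$ stably rational? Is $\M_{12,9}$ rational?
\end{statement}

\subsection*{Notation}
The ground field is $\C$. We write $\PP(V)$ for the space of lines in $V$ and $\approx$ for birational equivalence. A quotient $X/G$ is a variety with function field $\C(X)^G$. If $A$ is a finite $\C$-algebra, then $V_A:=V\otimes A$, and $z(p)\in V$ is the value of $z\in V_A$ at $p\in\Spec A$.

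Throughout, $(W,\omega)$ is a symplectic space of dimension $6$, with a fixed Lagrangian decomposition $W=U_0\oplus U_0^\vee$ such that $\omega(u,v)=v(u)$ for $u\in U_0$, $v\in U_0^\vee$. Further, $N$ is a space of dimension $5$ and $Y:=\Hom(N,W)$. We write $y=y'+y''$ for the components of $y\in Y$ with values in $U_0$ and $U_0^\vee$. For $y,z\in Y$ we define $[y,z]\in\bigwedge^2N^\vee$ by
\[
[y,z](e\wedge e'):=\omega(ye,ze')+\omega(ze,ye'),
\]
so that $[y,y]=2y^*\omega$. The space $H:=W\oplus W$ carries the quadratic form $q(w_1,w_2):=\omega(w_1,w_2)$, with bilinear form $\beta(w,\bar w):=\omega(w_1,\bar w_2)+\omega(\bar w_1,w_2)$.

\section{The Lagrangian Grassmannian and other known facts}

\subsection{Curves of genus $9$ (following Mukai)}
Let $\Sigma\subseteq\PP^{13}$ be the Grassmannian of Lagrangian subspaces of $W$. It has dimension $6$, degree $16$ and canonical bundle $\OO(-4)$. Let $\U\subseteq W\otimes\OO$ be the tautological bundle and $M\cong\U^\vee$ the quotient. We use the following part of [Mk], Theorems A and B.

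\begin{statement}{Theorem 1.1.1}
A smooth curve cut out on $\Sigma$ by five linear forms has genus $9$ and no $g^1_5$. If two such curves are isomorphic, an element of $\Sp(W)$ carries one onto the other.
\end{statement}

Such a curve has Clifford index $4$. Indeed a smaller index would give a $g^1_5$ or a $g^2_7$, and in genus $9$ a $g^2_7$ yields a $g^1_5$.

By Bott's theorem, the Schur power $S_\lambda M$ has no cohomology if $\lambda+(3,2,1)$ has a zero entry, or two entries with the same absolute value. Hence the following bundles on $\Sigma$ have no cohomology:
\[
\OO(-j),\ \U\otimes\U(-j)\ \ (1\le j\le3),\qquad \U(-j)\ \ (0\le j\le3),
\]
\[
M(-j)\ \ (1\le j\le4),\qquad (\operatorname{ad}M)(-j)\ \ (0\le j\le4). \tag{1.1.2}
\]
Moreover the only cohomology of $M$ is $H^0=W$, and the only cohomology of $\U\otimes\U=\Omega_\Sigma\oplus M(-1)$ is $H^1=\C$.

\subsection{Pfaffians}
For $U\in\Sigma$ the subspace $U^2:=U\oplus U$ is maximal isotropic in $H$. We call a maximal isotropic subspace of $H$ \emph{positive} if it lies in the same family as the $U^2$, that is, if it meets them in even dimension. A subbundle of $H\otimes\OO$, or a direct summand of $H_A$, is positive if it is isotropic with positive fibres.

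We recall a standard fact (see [Mm]). Let $\Lambda_1,\Lambda_2$ be positive subbundles on a scheme. Near a point where they meet in dimension $2k$, the map $\Lambda_1\to (H\otimes\OO)/\Lambda_2$ is the direct sum of an isomorphism and an alternating $2k\times2k$ matrix. The Pfaffians of these matrices glue to a section of the product of the two spinor line bundles. This section is identically zero if $\Lambda_1\cap\Lambda_2$ has a nowhere vanishing section. For $k=1$, it is zero exactly when the matrix is zero.

In particular, comparing $\U^2$ with a positive summand of $H_A$ on $\Sigma\times\Spec A$, we obtain a Pfaffian $h\in H^0(\Sigma,\OO(1))\otimes A$, defined up to a unit of $A$.

\subsection{Quotients}
Let a linear algebraic group $G$ act on an irreducible variety $X$.
\begin{itemize}
\item[(Q1)] If $G$ is connected and solvable, then $\C(X)$ is purely transcendental over $\C(X)^G$ (Rosenlicht; see [Po]).
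\item[(Q2)] If $G$ acts on a projective space $\PP$ preserving a complete flag, then $\C(X\times\PP)^G$ is purely transcendental over $\C(X)^G$ (see [Mi]). In particular linear actions of diagonalizable groups have rational quotients.
\item[(Q3)] If $G$ acts generically freely, then $G$-equivariant vector bundles on $X$, and maps between them, descend to a dense open subset of $X/G$ (see [Do], Section 4).
\end{itemize}

\section{Curves of genus $12$ in $\PP^6$}

\subsection{The construction}
Let $f=t^5+c_1t^4+c_2t^3+c_3t^2+c_4t$ be a polynomial and put
\[
A:=\C[t]/(f),\qquad A':=\C[t]/(f/t),\qquad D:=\Spec A,\qquad D':=\Spec A'.
\]
Let $\Res\colon A\to\C$ and $\Res'\colon A'\to\C$ be the coefficients of $t^4$ and $t^3$ in the reduced representatives. They define nondegenerate pairings on $A$ and $A'$, and $\Res(tg)=\Res'(g)$.

Choose a basis $e_0,\dots,e_4$ of $N$ and put
\[
a_1:=e_0+te_1-(t^3+c_1t^2)e_3,\qquad a_2:=e_2+te_3+t^2e_4.
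\]
These vectors span a direct summand $\ell\subseteq N_A$, which embeds $D$ in $\Gr(2,N)$. There is a polynomial identity
\[
a_1\wedge a_2=r_0+tr_1+t^2r_2+t^3r_3-f\,e_3\wedge e_4, \tag{2.1.1}
\]
where, modulo $e_3\wedge e_4$,
\begin{gather*}
r_0\equiv e_0\wedge e_2,\qquad r_1\equiv e_0\wedge e_3+e_1\wedge e_2,\\
r_2\equiv e_0\wedge e_4+e_1\wedge e_3+c_1e_2\wedge e_3,\qquad r_3\equiv e_1\wedge e_4+e_2\wedge e_3.
\end{gather*}
Let $R:=\langle r_0,\dots,r_3\rangle$, so that $\PP(R)$ is the linear span of $D$. Its annihilator $R^\perp\subseteq\bigwedge^2N^\vee$ has dimension $6$.

For $y\in Y$ put $\hat y:=(ya_1,ya_2)$. This embeds $Y$ in $H_A$, and also in $H_{A'}$. Since $\beta(\hat y,\hat z)=[y,z](a_1\wedge a_2)$, formula (2.1.1) gives
\[
\Res\beta(\hat y,\hat z)=0\qquad\text{for all }y,z\in Y. \tag{2.1.2}
\]
Fix $x\in Y$ with kernel $\langle e_0,e_2\rangle$ and image $U_0$, and let $u_i:=xe_i$ for $i=1,3,4$. Then $\hat x=t\xi$, where
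\[
\xi:=\bigl(u_1-(t^2+c_1t)u_3,\ u_3+tu_4\bigr).
\]

Our parameter space is the variety $T=T_f$ of positive summands $\Lambda\subseteq H_{A'}$ containing $\xi$. It is the Weil restriction from $D'$ of a spinor tenfold. So it is smooth and irreducible of dimension $40$, and the $T_f$ form a smooth family as $f$ varies.

We shall use the open subset $T^\circ\subseteq T$ where $\dim\Lambda(p)\cap U_0^2=2$ for all $p\in D'$. By Section 1.2, for $\Lambda\in T^\circ$ the module $F:=\Lambda\cap(U_0^2)_{A'}$ is a summand of rank $2$ containing $\xi$. Then $\Lambda$ is the graph of an alternating map
\[
\theta\colon F^\perp\longrightarrow (U_0^2)_{A'}/F,\qquad F^\perp\subseteq (U_0^\vee\oplus U_0^\vee)_{A'}. \tag{2.1.3}
\]
Thus $T^\circ$ is a vector bundle of rank $24$ over the variety of all such $F$. The latter is the Weil restriction of a $\PP^4$, so it is rational of dimension $16$.

To $\Lambda\in T$ we attach
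\[
V:=\{\,y\in Y\mid \hat y\in\Lambda\text{ in }H_{A'}\,\},\qquad B:=\{\,y\in\PP(V)\mid y^*\omega=0\,\},
\]
where $B$ has the scheme structure given by these quadratic equations.

\begin{statement}{Lemma 2.1.4}
We have $x\in V$ and $\dim V\ge7$. Moreover $y^*\omega\in R^\perp$ for all $y\in V$.
\end{statement}

\begin{proof}
Clearly $x\in V$. The space $V$ is the kernel of the map $Y\to H_{A'}/\Lambda$ between spaces of dimensions $30$ and $24$. By (2.1.2) the nonzero functional $\Res'\beta(\xi,\cdot)$ kills its image, so $\dim V\ge7$. For $y\in V$ the element $q(\hat y)\in A$ vanishes in $A'$, so it is a scalar multiple of $f/t$. By (2.1.2) it is zero, which means that $y^*\omega$ kills $R$.
\end{proof}

So $B$ is cut out by six quadrics. Its points have isotropic image, hence rank at most $3$. On the open subscheme $B_3\subseteq B$ of points of rank $3$, the image of the tautological map $N\otimes\OO(-1)\to W\otimes\OO$ is isotropic and locally contains a subbundle of rank $3$. Hence it is a Lagrangian subbundle, and it defines a morphism $\varphi\colon B_3\to\Sigma$.

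We call $\Lambda$ \emph{good} if it satisfies the three conditions below. The first one is:
\begin{itemize}
\item[(G1)] $\dim V=7$, and for each $p\in D$ the image of $V\to H$, $y\mapsto\hat y(p)$, is a positive subspace.
\end{itemize}
If (G1) holds, then $V$ generates a positive summand $\tilde\Lambda\subseteq H_A$ which reduces to $\Lambda$. The kernel of $V_A\to\tilde\Lambda$ is a summand of rank one, and it defines a morphism $\iota\colon D\to\PP(V)$ with $\iota(0)=x$. Let $h$ be the Pfaffian of $\tilde\Lambda$, and let $\Gamma\subseteq\Sigma$ be the zero scheme of its five coefficients. The other two conditions are:
\begin{itemize}
\item[(G2)] $B=B_3$ and $\varphi$ is injective;
\item[(G3)] $\Gamma$ is a smooth curve, disjoint from $\varphi\iota(D)$.
\end{itemize}
The last condition makes sense by the first part of the next lemma.

\begin{statement}{Lemma 2.1.5}
Assume {\rm(G1)}.
\begin{itemize}
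\item[(a)] The morphism $\iota$ factors through $B$. If $\iota(D)\subseteq B_3$, then $\iota$ is an embedding and the kernel of the tautological map along $\iota(D)$ is $\ell$.
\item[(b)] The morphism $\varphi$ maps the scheme $B_3\setminus\iota(D)$ into $\Gamma$.
\item[(c)] For each $U\in\Gamma$ the space $V_U:=V\cap\Hom(N,U)$ is nonzero.
\item[(d)] If {\rm(G2)} holds and $\Gamma\cap\varphi\iota(D)=\emptyset$, then $\varphi\colon B\setminus\iota(D)\to\Gamma$ is an isomorphism of schemes. Moreover $\dim\tilde\Lambda(p)\cap U^2=2$ for all $U\in\Gamma$ and $p\in D$.
\end{itemize}
\end{statement}

\begin{proof}
(a) Let $z\in V[t]$ represent $\iota$. Both $za_1$ and $za_2$ are divisible by $f$, so $z^*\omega(a_1\wedge a_2)$ is divisible by $f^2$. As $z^*\omega$ kills $R$, it follows from (2.1.1) that $f$ divides $z^*\omega(e_3\wedge e_4)$. Modulo $f$ the form $z^*\omega$ is defined on $\bigwedge^2(N_A/\ell)$, which is generated by $r_2$, $r_3$ and $e_3\wedge e_4$. So it vanishes. If $z$ has rank $3$ at each point of $D$, its kernel is $\ell$. Then the embedding $D\to\Gr(2,N)$ factors through $\iota$.

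(b) For $y\notin\iota(D)$ the vector $\hat y$ vanishes at no point of $D$. So on $(B_3\setminus\iota(D))\times D$ the intersection $\tilde\Lambda\cap\varphi^*\U^2$ locally has a nowhere vanishing section. Now apply Section 1.2.

(c) For $U\in\Sigma$ consider the complex
\[
\tilde\Lambda\cap U_A^2\longrightarrow U_A^2/\Hom(N,U)\longrightarrow V^\vee, \tag{2.1.6}
\]
whose second arrow is induced by $\Res\beta$. The kernel of the first arrow is $V_U$, the cokernel of the second is $V_U^\vee$, and the middle term has dimension $15$. Therefore $\dim\tilde\Lambda\cap U_A^2\le8+2\dim V_U$, with equality if and only if (2.1.6) is exact.

Over a local factor $\C[s]/(s^e)$ of $A$, the alternating matrix of Section 1.2 is congruent to a sum of $2\times2$ blocks with entries $\pm s^{k_i}$, $0\le k_i\le e$. Its kernel has dimension $2\sum k_i$. If $U\in\Gamma$, the Pfaffian vanishes, so $\sum k_i\ge e$. Hence $\dim\tilde\Lambda\cap U_A^2\ge10$ and $V_U\ne0$.

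(d) Now $V_U=\C y$ with $y\notin\iota(D)$. So (2.1.6) is exact and $\sum k_i=e$ at each point of $D$. The kernel contains the nowhere vanishing vector $\hat y$, so one $k_i$ equals $e$ and the others are zero. This proves the last assertion.

It follows that the alternating matrices on $\Gamma\times D$ have size $2$, so they vanish identically. Thus (2.1.6) is the fibre of a complex of vector bundles on $\Gamma$. Being exact in the middle on each fibre, this complex is locally split. The kernel of its first map is then a line subbundle of $V\otimes\OO_\Gamma$, compatible with base change. It defines the inverse of $\varphi$.
\end{proof}

\subsection{Existence of good summands}
We check the conditions in the most degenerate case, where the five points of $D$ coincide.

\begin{statement}{Lemma 2.2.1}
Let $f=t^5$. The general $\Lambda\in T$ satisfies {\rm(G1)} and $U_0\notin\Gamma$.
\end{statement}

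\begin{proof}
Both conditions are open, so one example suffices. Here $A'=\C[t]/(t^4)$. In (2.1.3) we take $F$ generated by
\[
\xi=(u_1-t^2u_3,\ u_3+tu_4),\qquad \eta:=(u_3+tu_4+t^3u_1,\ 0).
\]
For $\gamma\in\Hom(U_0,U_0^\vee)$ put $\gamma_{ij}:=\gamma(u_i)(u_j)$. Then
\begin{align*}
\beta(\xi,\gamma\xi)&=(\gamma_{31}-\gamma_{13})+t(\gamma_{41}-\gamma_{14})+t^3(\gamma_{34}-\gamma_{43}),\\
\beta(\eta,\gamma\xi)&=\gamma_{33}+t(\gamma_{34}+\gamma_{43})+t^2\gamma_{44}+t^3\gamma_{31}.
\end{align*}
Let $K$ be the space of those $\gamma$ for which both expressions vanish modulo $t^3$. It has coordinates $\gamma_{11},\gamma_{13},\gamma_{14},\gamma_{34}$. On $K$ the two expressions are $t^3\epsilon_1(\gamma)$ and $t^3\epsilon_2(\gamma)$, with $\epsilon_1=2\gamma_{34}$ and $\epsilon_2=\gamma_{13}$.

Choose a symplectic form $\Theta$ on $K$ which is nondegenerate on the plane $K_0:=\ker\epsilon_1\cap\ker\epsilon_2$. The map $\gamma\mapsto\gamma\xi(0)$ is injective on $K$. So there is an alternating map $\theta_0\colon U_0^\vee\oplus U_0^\vee\to U_0^2$ with
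\[
\beta(\theta_0\gamma\xi(0),\delta\xi(0))=\Theta(\gamma,\delta),\qquad\gamma,\delta\in K.
\]
We take $\theta:=t^2\theta_0$.

Let $y\in V$ satisfy $\widehat{y''}(0)=0$. Then $y''=\gamma x$ for some $\gamma$, and $t\gamma\xi\in F^\perp$ means that $\gamma\in K$. Moreover $\widehat{y'}=g_1\xi+g_2\eta+t^3\theta_0\gamma\xi$ with $g_1,g_2\in A'$. Applying (2.1.2) to $y'$ and $\delta x$ gives
\[
g_1(0)\epsilon_1(\delta)+g_2(0)\epsilon_2(\delta)+\Theta(\gamma,\delta)=0\qquad\text{for all }\delta\in K. \tag{2.2.2}
\]

Suppose first that $\hat y(0)=0$. Then $g_1(0)=g_2(0)=0$, so $\gamma=0$. Thus $y=kx$ with $k\in\End(U_0)$, and $k\xi\equiv b_1\xi+b_2\eta$ modulo $t^3$ for some $b_1,b_2$. The second component reads $ku_3+tku_4\equiv b_1(u_3+tu_4)$. The coefficient of $t^2$ shows that $b_1$ is constant. Subtracting a scalar from $k$, we may assume $b_1=0$ and $ku_3=ku_4=0$. The first component then reads $ku_1\equiv b_2(u_3+tu_4)$. The coefficient of $t$ gives $b_2(0)=0$, so $k=0$. Therefore $V/\C x$ injects into $\Lambda(0)$. With Lemma 2.1.4 this gives (G1).

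Suppose now that $U_0\in\Gamma$. By Section 1.2, $\tilde\Lambda\cap(U_0^2)_A$ is then a summand of rank $2$ lifting $F$. Let $\tilde\xi$ be a lift of $\xi$ in it. By (G1) there is $y\in V$ with $\hat y(0)=\eta(0)$. For this $y$, formula (2.2.2) says that $\Theta(\gamma,\cdot)=-\epsilon_2$. In particular $\gamma\ne0$ and $\epsilon_2(\gamma)=0$. Also $0=\beta(\tilde\xi,\hat y)=t^4\epsilon_1(\gamma)$ in $A$. So $\gamma$ is a nonzero vector of $K_0$ orthogonal to $K_0$, a contradiction.
\end{proof}

\begin{statement}{Lemma 2.2.3}
Let $f=t^5$. The general $\Lambda\in T$ is good.
\end{statement}

\begin{proof}
Since $\varphi(x)=U_0\notin\Gamma$, Lemma 2.1.5(b) shows that $x$ is an isolated point of $B$. The points $y\in\PP(V)$ with $\hat y(0)\in\C\xi(0)$ form a line. It is the tangent line to $\iota(D)$, because $\iota=x+tx_1+\cdots$ with $\hat x_1(0)=-\xi(0)$. This line is not contained in $B$, and all the quadrics defining $B$ vanish on it to order two at $x$. So it meets $B$ only at $x$.

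Let $I\subseteq\PP(Y)$ be the scheme $y^*\omega=0$. Let $J\subseteq I$ be defined by $\beta(\xi,\hat y)=0$ in $A'$ and $\hat y(0)\notin\C\xi(0)$. By (2.1.2) the first condition consists of three linear equations.

We claim that these equations are independent on $\Hom(N,U)$, for $U\in\Sigma$, unless $U$ contains $u_1$ and $u_3$. Take $w\in U$ and put $m_i:=\omega(u_i,w)$. For $y=e_j^\vee\otimes w$, $j=0,\dots,4$, the values of $\beta(\xi,\hat y)$ are
\[
-(m_3+tm_4),\quad -t(m_3+tm_4),\quad m_1-t^2m_3,\quad tm_1,\quad t^2m_1.
\]
They span $\langle1,t,t^2\rangle$ unless $m_1=m_3=0$, which proves the claim.

The rank $3$ locus of $I$ is an open subscheme of the $\PP^{14}$-bundle $\PP(\Hom(N,\U))$ over $\Sigma$. The exceptional $U$ form a line, so they account for a subset of dimension at most $15$. The locus of rank at most $2$ in $I$ is irreducible of dimension $7+9=16$ and spans $\PP(Y)$, so it meets $J$ in dimension at most $15$. Hence $J$ is smooth of dimension $17$ outside a subset of dimension at most $15$.

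The scheme $\{(\Lambda,y)\in T\times J\mid\hat y\in\Lambda\}$ is smooth over $J$ of relative dimension $24$: its fibres parametrize the positive summands containing an isotropic summand of rank $2$. Its fibre over the general $\Lambda\in T$ is $B\setminus\{x\}$. Since $\dim T=40$, generic smoothness shows that $B\setminus\{x\}$ is smooth of pure dimension one, or empty, and that $B=B_3$.

By Lemma 2.1.5(b),(c), the set $\Gamma$ is the image of $B\setminus\{x\}$. Being cut out on $\Sigma$ by five equations, $\Gamma$ is then nonempty of pure dimension one. The fibres of $\varphi$ are linear spaces. A fibre of positive dimension would be a connected component of the smooth curve $B\setminus\{x\}$, and its image would be an isolated point of $\Gamma$. So (G2) holds, and (G3) follows from Lemma 2.1.5(d).
\end{proof}

\begin{statement}{Proposition 2.2.4}
For each $n=1,\dots,5$ there is a polynomial $f$ as above, with exactly $n$ distinct roots, such that:
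\begin{itemize}
\item[(a)] the general $\Lambda\in T_f$ is good;
\item[(b)] every endomorphism of $N$ preserving $\ell$ is a scalar;
\item[(c)] $\PP(R)\cap\Gr(2,N)$ is finite.
\end{itemize}
\end{statement}

\begin{proof}
Conditions (G1)--(G3) are open in the total space of the smooth family $(T_f)$. Thus (a) is an open condition on $f$, and so are (b) and (c). Every neighbourhood of $t^5$ contains polynomials with exactly $n$ distinct roots. So it suffices to treat $f=t^5$, where (a) is Lemma 2.2.3.

For (b), let $ka_2=g_1a_1+g_2a_2$ with $g_1,g_2\in A$. The left side has degree at most $2$ in $t$. The coefficients of $e_0,e_1$ show that $\deg g_1\le1$, those of $e_2,e_4$ that $g_2$ is constant, and that of $e_3$ that $g_1=0$. After subtracting a scalar, $k$ kills $e_2,e_3,e_4$. Then $ka_1$ has degree at most $1$, and the same comparison gives $ka_1=0$.

For (c), let $r=\sum z_ir_i$. Up to constant factors, $z_3^2$, $z_2^2-z_1z_3$ and $z_1^2-z_0z_2$ are coefficients of $r\wedge r$. So $r\wedge r=0$ forces $r\in\C r_0$.
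\end{proof}

From now on $f$ is as in Proposition 2.2.4.

\subsection{The curve of genus $9$}
Let $\Lambda$ be good. By Lemma 2.1.5, $B$ is the disjoint union of a curve $C'\cong\Gamma$ and a finite scheme $B_0\supseteq\iota(D)$. Put $L:=\OO_{C'}(1)$.

\begin{statement}{Proposition 2.3.1}
The line bundle $L$ is nonspecial of degree $15$. The natural maps $V^\vee\to H^0(L)$ and $N\to H^0(\varphi^*\U\otimes L)$ are isomorphisms.
\end{statement}

\begin{proof}
We resolve $L$ on a surface containing $\Gamma$. Let $S\subseteq\Sigma$ be the zero scheme of the four coefficients of the image of $h$ in $H^0(\OO(1))\otimes A'$. The smooth curve $\Gamma$ is a hyperplane section of $S$. So $S$ is a normal complete intersection surface with $\omega_S\cong\OO_S$ and $H^1(\OO_S)=0$. It contains $U_0$, because $\xi\in\Lambda$. By the Koszul complex and (1.1.2),
\[
H^0(M|_S)=W,\qquad H^1(M|_S)=H^2(M|_S)=0,\qquad \End(M|_S)=\C.
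\]

Let $\E$ be the cokernel of the map $\U^2_{A'}\to(H_{A'}/\Lambda)\otimes\OO$ on $\Sigma$. It is killed by $h$ and flat over $A'$. Its fibres $E_p$, $p\in D'$, have resolutions
\[
0\longrightarrow\U^2\longrightarrow\OO^6\longrightarrow E_p\longrightarrow0,
\]
so they are Cohen--Macaulay of dimension $5$. Near $\Sigma\times\{p\}$, the ideal of $S\times D'$ is generated by $h$ and three linear forms, and these three form a regular sequence on $E_p$. Hence $\E|_S$ is flat over $A'$, and it is an iterated extension of four sheaves $E_p|_S$. These are maximal Cohen--Macaulay, of rank $2$ by Lemma 2.1.5(d). The Koszul complex of the three forms and (1.1.2) give
\[
H^0(\E|_S)=H_{A'}/\Lambda,\qquad H^i(\E|_S)=H^i(\U\otimes\E|_S)=0\quad(i>0).
\]

Let $\LL$ be the cokernel of the map $\Hom(U_0,M)\to\E$, $\gamma\mapsto\gamma\xi$. By (2.1.2) the subspaces $\Hom(U_0,W)\xi$ and $Y$ of $H_{A'}$ are orthogonal for $\Res'\beta$. Their dimensions $18$ and $30$ add up to $48$. So $H_{A'}/(\Lambda+\Hom(U_0,W)\xi)=V^\vee$, and $\LL$ is the cokernel of $\U^2_{A'}\to V^\vee\otimes\OO$. The scheme of rank one quotients of $\LL$ is therefore $\{(y,U)\in\PP(V)\times\Sigma\mid y(N)\subseteq U\}$, which is $B$. By (G2) the sheaf $\LL$ is locally cyclic, so $\LL=\varphi_*\OO_B(1)$. Thus $\LL|_S=L\oplus\LL_0$, where $\LL_0$ has finite length and is nonzero at $U_0$.

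The natural section of $\Hom(U_0,M)$ vanishes only at $U_0$, and it maps to zero in $\E$ since $\xi\in\Lambda$. Its cokernel on $S$ is torsion free of rank $8$. It maps generically onto $\E|_S$, which also has rank $8$, so it injects. We obtain an exact sequence
\[
0\longrightarrow\OO_S\longrightarrow\Hom(U_0,M)|_S\longrightarrow\E|_S\longrightarrow L\oplus\LL_0\longrightarrow0. \tag{2.3.2}
\]
It gives $H^1(L)=0$ and $h^0(L)+h^0(\LL_0)=24-18+2=8$. Hence $d:=\deg L\le15$.

Tensoring (2.3.2) with $\U$ shows that $H^1(\U\otimes L)$ is the cokernel of $H^2(\U|_S)\to H^2(\U\otimes\Hom(U_0,M)|_S)$. This map is Serre dual to the inclusion $U_0\subseteq W$. So $H^1(\U\otimes L)=0$, and $h^0(\U\otimes L)=3d-40$ by Riemann--Roch. The rank $3$ bundle $\U\otimes L$ is generated by $N$, so $3d-40\ge3$. We conclude that $d=15$, that $\LL_0$ is the residue field at $U_0$, and that $h^0(\U\otimes L)=5$.

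By (2.3.2), the kernel of the connecting map $H^0(L)\oplus H^0(\LL_0)\to H^2(\OO_S)$ has dimension $7$. It is the image of $H^0(\E|_S)$, hence of $V^\vee$. At $U_0$ the first map of (2.3.2) is not split and $\E|_S$ is maximal Cohen--Macaulay. So the class of (2.3.2) has a nonzero component in $\Ext^2(\LL_0,\OO_S)$. By Serre duality the connecting map is nonzero on $H^0(\LL_0)$. Thus $V^\vee\cong H^0(L)$.

Finally, suppose that $0\neq e\in N$ gives the zero section of $\U\otimes L$. Since $C'$ spans $\PP(V)$, every $y\in V$ kills $e$. In particular $e\in\ker x=\ell(0)$. Then $\tilde\Lambda(0)\subseteq H=\Hom(\ell(0),W)$ is the space of maps killing $e$. This space meets $U_0^2$ in dimension $3$, so it is not positive. This contradicts (G1).
\end{proof}

\begin{statement}{Corollary 2.3.3}
The curve $C'\subseteq\PP(V)$ is projectively normal. The six quadrics defining $B$ are a basis of the quadrics through $C'$, and $B_0=\iota(D)$.
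\end{statement}

\begin{proof}
By [G--L], Theorem 1, a very ample line bundle $L$ of degree at least $2g+1-2h^1(L)-\operatorname{Cliff}$ on a curve of genus $g$ is normally generated. Here this bound is $15$, by Theorem 1.1.1. So $C'$ lies on exactly $28-22=6$ quadrics. Our six quadrics are independent, since $B$ has an isolated point in $\PP^6$. The contribution of $C'$ to their intersection number $64$ is $(12-7)\cdot15-16=59$ (see [Fu], Section 9.1). Hence $B_0$ has length $5$.
\end{proof}

\subsection{The curve of genus $12$}
For $\Lambda$ good and $\alpha\in\PP(R^\perp)$ let
\[
X_\alpha:=\{\,y\in\PP(V)\mid y^*\omega\in\C\alpha\,\}.
\]
This scheme is cut out by five of the six quadrics. The following is Verra's linkage, with $D$ possibly nonreduced.

\begin{statement}{Proposition 2.4.1}
Every $X_\alpha$ has dimension one. For general $\alpha$ we have $X_\alpha=C\cup C'$, where $C$ is a smooth connected curve of genus $12$ containing $\iota(D)$. It is embedded by the complete linear system $|K_C-\iota(D)|$, and it lies on exactly five independent quadrics.
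\end{statement}

\begin{proof}
A component of $X_\alpha$ of dimension at least $2$ would meet a sixth quadric in a subscheme of $B$. So it would be a surface having the reduced curve $C'$ as a quadric section. This is impossible, because $\deg C'$ is odd.

Let $\alpha$ be general. By Bertini's theorem $X_\alpha$ is smooth outside $B$. The scheme $B_0\cong D$ is curvilinear, so the differentials of the six quadrics have rank at least $5$ at its points. Hence $X_\alpha$ is smooth there as well.

At each point of $C'$ exactly one quadric of the system is singular, up to scalars. This defines a morphism $C'\to\PP^5$, and the hyperplane given by $\alpha$ pulls back to a reduced divisor $Z$ on $C'$. Outside $Z$, the five quadrics generate the ideal of $C'$. At a point of $Z$ we can write the ideals of $C'$ and $X_\alpha$ as $(q_1,\dots,q_4,q_6)$ and $(q_1,\dots,q_4,gq_6)$, where $g$ is a local parameter on $C'$. So $X_\alpha=C\cup C'$, with $C$ smooth and meeting $C'$ in nodes along $Z$.

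By liaison [P--S], the curve $C$ is arithmetically Cohen--Macaulay, hence connected and linearly normal. It has degree $17$ and genus $9+\frac32(17-15)=12$. Moreover
\[
H^0(\mathcal I_C(k))/H^0(\mathcal I_{X_\alpha}(k))\cong H^0(\omega_{C'}(k-3)),
\]
which is zero for $k\le2$. A sixth quadric cuts out the divisor $Z+\iota(D)$ on $C$. Therefore $\omega_C\cong\OO_C(3)(-Z)\cong\OO_C(1)(\iota(D))$.
\end{proof}

\section{The rationality of $\M_{12,n}$ for $1\le n\le5$}

Let $f$ have $n$ distinct roots $p_1,\dots,p_n$. Proposition 2.4.1 gives a rational map
\[
\mu_n\colon T\times\PP(R^\perp)\dashrightarrow\M_{12,n},\qquad(\Lambda,\alpha)\longmapsto(C,\iota(p_1),\dots,\iota(p_n)).
\]
We show that its general fibres are the orbits of a solvable group.

\subsection{The group}
Let $G$ be the group of pairs $(g,k)$ with the following properties: $g$ is a symplectic similitude of $W$; the element $k\in\GL(N)$ preserves the subscheme $D\subseteq\Gr(2,N)$ and fixes each of its closed points; and $gxk^{-1}\in\C x$.

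The group $G$ acts on $Y$ by $y\mapsto gyk^{-1}$, and it preserves $R$. It acts semilinearly on $H_A=\Hom_A(\ell,W_A)$. It preserves the ideal $(t)\subseteq A$ and its annihilator $(f/t)$, so it acts on $H_{A'}$, preserving $A'\xi$. Hence $G$ acts on $T\times\PP(R^\perp)$, and $\mu_n$ is invariant.

The normal subgroup where $k$ is a scalar acts through the group $G_0$ of the maps
\[
(u,v)\longmapsto(\lambda u+\sigma v,\ \nu v),\qquad\lambda,\nu\in\C^*,\quad\sigma\in S^2U_0. \tag{3.1.1}
\]
Let $\overline G$ be the quotient of $G$ by this subgroup. By Proposition 2.2.4(b), $\overline G$ embeds in the group of automorphisms of $D$ fixing each closed point. The latter is connected and solvable of dimension $5-n$.

In the coordinates (2.1.3), the element (3.1.1) fixes $F$ and sends $\theta$ to $(\lambda\theta+\sigma)/\nu$. So $P:=T/G_0$ is birational to the projectivization of a vector bundle of rank at least $24-6$ over a rational variety of dimension $16$. Thus \emph{$P$ is rational and $\dim P\ge33$.}

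\subsection{The fibres of $\mu_n$}

\begin{statement}{Proposition 3.2.1}
The map $\mu_n$ induces a birational equivalence $(P\times\PP(R^\perp))/\overline G\approx\M_{12,n}$. The group $\overline G$ is connected and solvable of dimension $5-n$.
\end{statement}

\begin{proof}
Suppose that $(\Lambda_1,\alpha_1)$ and $(\Lambda_2,\alpha_2)$ give isomorphic pointed curves. An isomorphism between them preserves the divisor $\iota(D)$. By Proposition 2.4.1 it is induced by a linear isomorphism $j\colon V_1\to V_2$. This map preserves the five quadrics, so it carries $C_1'$ to $C_2'$. By Corollary 2.3.3 it carries $B_1$ to $B_2$.

Assume for the moment that the resulting isomorphism $\Gamma_1\to\Gamma_2$ is the restriction of some $g\in\Sp(W)$. By Proposition 2.3.1, evaluation identifies $N$ with the space of linear maps $\psi\colon V_i\to W$ such that $\psi(y)\in\varphi(y)$ for all $y\in C_i'$. Hence there is $k\in\GL(N)$ with $j(y)=gyk^{-1}$ for all $y\in V_1$. Taking kernels along $\iota(D)$, we see from Lemma 2.1.5(a) that $k$ preserves $D$ and fixes its closed points. Also $j(x)\in\C x$. So $(g,k)$ lies in $G$, and it carries $(\Lambda_1,\alpha_1)$ to $(\Lambda_2,\alpha_2)$.

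By Theorem 1.1.1, our assumption always holds up to an automorphism of $\Gamma_1$. So the fibres of $\mu_n$ are finite unions of orbits, and they are single orbits where $\Gamma$ has no nontrivial automorphism. Since
\[
\dim (P\times\PP(R^\perp))/\overline G\ \ge\ 33+5-\dim\overline G\ \ge\ 33+n=\dim\M_{12,n},
\]
the map $\mu_n$ is dominant and $\dim\overline G=5-n$. Thus $\overline G$ is the whole group of automorphisms of $D$ fixing each closed point.

Up to the ordering of the points, the pointed curve is determined by $\Gamma$, the line bundle $L$, and a hyperplane in the space of quadrics through $C'$. So the curves $\Gamma$ fill up a subset of $\M_9$ of dimension at least $34-9-5=20$. Curves with a nontrivial automorphism form a subset of dimension $17$. Hence the general fibre of $\mu_n$ is a single orbit.
\end{proof}

\begin{statement}{Main Theorem for $n\le5$}
The moduli space $\M_{12,n}$ is rational for $1\le n\le5$.
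\end{statement}

\begin{proof}
Put $K:=\C(P)^{\overline G}$. By (Q1), $\C(P)$ is purely transcendental over $K$, say of degree $a$. The group $\overline G$ preserves a complete flag in $\PP(R^\perp)$. So by (Q2) and Proposition 3.2.1, the field $\C(\M_{12,n})$ is purely transcendental over $K$, of degree at least $a+5-\dim\overline G\ge a$. It is therefore isomorphic to a purely transcendental extension of $\C(P)$. Since $P$ is rational, the statement follows.
\end{proof}

\section{The rationality of $\M_{12,n}$ for $6\le n\le8$}

In this section $f$ has five distinct roots and $n=5+m$, with $1\le m\le3$. The plan is to choose the $m$ further points first, and $\Lambda$ afterwards.

\subsection{Symmetric coordinates}
The basis $e_i$ and the vectors $u_i$, $r_i$ of Section 2 are no longer needed, and we reuse these letters. Indices are taken modulo $3$. Write $N=\ell_0\oplus\langle e_1,e_2,e_3\rangle$, where $\ell_0$ is the plane $z_1+z_2+z_3=0$ in $\C^3$. Put
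\[
n_1:=(0,1,-1),\qquad n_2:=(-1,0,1),\qquad n_3:=(1,-1,0).
\]
For each of the four vectors $\varepsilon\in\{\pm1\}^3$ with $\varepsilon_1\varepsilon_2\varepsilon_3=1$, let $\ell_\varepsilon:=\{z+\sum\varepsilon_jz_je_j\mid z\in\ell_0\}$. The Pl\"ucker vectors of $\ell_0$ and $\ell_\varepsilon$ are $r_0$ and $r_0+\sum\varepsilon_jr_j$, where
\[
r_0:=n_1\wedge n_2,\qquad r_j:=e_j\wedge n_j+e_{j+1}\wedge e_{j+2}\quad(j=1,2,3).
\]
The vector $b_0r_0+\dots+b_3r_3$ is decomposable if and only if $b_1^2=b_2^2=b_3^2$ and $b_0b_j=b_{j+1}b_{j+2}$ for $j=1,2,3$. These equations give exactly our five planes.

An endomorphism of $N$ preserving the five planes preserves four planes in general position in $N/\ell_0$, so it acts there as a scalar. After subtracting this scalar, it maps $\ell_\varepsilon$ into $\ell_\varepsilon\cap\ell_0=0$, so it vanishes.

The pairs consisting of a point of $\Gr(2,N)$ and a $\PP^3\subseteq\PP(\bigwedge^2N)$ through it form an irreducible variety of dimension $24=\dim\operatorname{PGL}(N)$. We have just seen that $(\ell_0,\langle r_0,\dots,r_3\rangle)$ has finite stabilizer. So has the pair $(\ell(0),R)$, by Proposition 2.2.4. Both therefore lie in the dense orbit. Hence we may assume that $R=\langle r_0,\dots,r_3\rangle$, $\ker x=\ell_0$ and $D'=\{\ell_\varepsilon\}$.

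A point of $T$ is now a collection of four positive subspaces $\Lambda_\varepsilon\subseteq\Hom(\ell_\varepsilon,W)$ containing $x|_{\ell_\varepsilon}$. We put $u_j:=xe_j$, and we denote by $v_1,v_2,v_3$ the dual basis of $U_0^\vee$.

\subsection{The incidence varieties}
Consider
\[
\Y_m:=\{\,(\Lambda,\alpha,y_1,\dots,y_m)\mid\Lambda\text{ good},\ \alpha\in R^\perp,\ y_j\in V,\ y_j^*\omega=\alpha\,\}.
\]
Let $G_1\subseteq G_0$ be the subgroup $\nu=1$ in (3.1.1), and let $\Delta:=\{(\nu_1,\dots,\nu_m)\in(\C^*)^m\mid\nu_1^2=\dots=\nu_m^2\}$. The group $\Delta$ acts on $\Y_m$ by $y_j\mapsto\nu_jy_j$, $\alpha\mapsto\nu_1^2\alpha$. It accounts for the scalars of $G_0$ and for the sign changes of the $y_j$.

\begin{statement}{Lemma 4.2.1}
The variety $\Y_m$ is irreducible, and $\Y_m/(G_1\times\Delta)\approx\M_{12,5+m}$.
\end{statement}

\begin{proof}
The variety $\Y_m$ is defined by $6m$ equations in a smooth variety of dimension $46+7m$. So its components have dimension at least $46+m$. By Proposition 2.4.1, the fibres of $\Y_m\to T\times R^\perp$ have dimension at most $m$ where $\alpha\ne0$. The locus $\alpha=0$ has dimension $40+2m<46+m$. So every component dominates $T\times R^\perp$.

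The general fibre is the $m$-th power of the double cover of $C\setminus B$ defined by the square root of a sixth quadric. This quadric has simple zeros at $\iota(D)$, so the cover is irreducible. This proves the first assertion. The second follows from Proposition 3.2.1 for $n=5$, where $\overline G$ is trivial, because the general $C$ has no nontrivial automorphism.
\end{proof}

Let $\X_m\subseteq R^\perp\times Y^m$ be the scheme of all $(\alpha,y_1,\dots,y_m)$ such that
\[
[x,y_j]\in R^\perp,\qquad y_j^*\omega=\alpha,\qquad[y_j,y_k]\in R^\perp\quad(j<k), \tag{4.2.2}
\]
and such that, for each $\varepsilon$, the restrictions of $x,y_1,\dots,y_m$ to $\ell_\varepsilon$ are linearly independent. These restrictions span an isotropic subspace $\Pi_\varepsilon\subseteq\Hom(\ell_\varepsilon,W)$.

The collections of positive subspaces $\Lambda_\varepsilon\supseteq\Pi_\varepsilon$ form a smooth fibration $\mathcal Z_m\to\X_m$ with irreducible fibres. The general point of $\Y_m$ lies in $\mathcal Z_m$, because $C$ spans $\PP(V)$ and $V\to\Lambda_\varepsilon$ is surjective. Moreover $\Y_m\cap\mathcal Z_m$ is open in $\mathcal Z_m$. So $\Y_m$ is birational to the restriction of $\mathcal Z_m$ to one irreducible component $\X_m^\circ$ of $\X_m$.

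The first condition in (4.2.2) involves only $y_j''$. It defines a linear subspace $Y''\subseteq\Hom(N,U_0^\vee)$. For fixed $y_1'',\dots,y_m''\in Y''$, the other conditions read
\[
[y_j',y_j'']=\alpha,\qquad[y_j',y_k'']+[y_j'',y_k']\in R^\perp. \tag{4.2.3}
\]
They are \emph{linear} in $(\alpha,y_1',\dots,y_m')$. So exactly one component of $\X_m$, if any, dominates $(Y'')^m$, and it is birationally a vector bundle. We must show that $\X_m^\circ$ is this component.

\subsection{The dominant component}

\begin{statement}{Proposition 4.3.1}
The projection $\X_m^\circ\to(Y'')^m$ is dominant for $m\le3$.
\end{statement}

\begin{proof}
It suffices to treat $m=3$. We exhibit a point of $\X_3^\circ$ at which $\X_3\to(Y'')^3$ is smooth.

The group of the four vectors $\varepsilon$ acts on $N$ and $W$: it fixes $\ell_0$ and multiplies $e_j,u_j,v_j$ by $\chi_j(\varepsilon):=\varepsilon_j$. It fixes $x$ and permutes the planes $\ell_\varepsilon$ simply transitively. The space $R^\perp$ is the sum of three eigenspaces of dimension $2$, with characters $\chi_1,\chi_2,\chi_3$. We write $\ell_+$ for $\ell_{(1,1,1)}$.

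Choose general scalars $s_1,s_2,s_3$ and define $y_j\in Y$, of character $\chi_j$, by
\[
y_j|_{\ell_0}=-z_jv_j,\qquad y_je_j=0,\qquad y_je_k=v_l+s_ju_l\quad\text{for }\{j,k,l\}=\{1,2,3\}.
\]
Each $y_j$ has Lagrangian image. Because of the characters, each remaining condition in (4.2.2) has to be checked on only one of the $r_i$. We find
\[
[x,y_1](r_1)=1-1=0,\qquad[y_1,y_2](r_3)=(s_1-s_2)+(s_2-s_1)=0,
\]
and the other cases follow by symmetry. The component of $\sum b_jy_j|_{\ell_+}$ in $\langle u_1,v_1\rangle$ is
\[
-b_1z_1v_1+b_2z_3(v_1+s_2u_1)+b_3z_2(v_1+s_3u_1), \tag{4.3.2}
\]
and the other two components are similar. The coefficient of $v_1$ vanishes only if $-b_1=b_2=b_3$. It follows that $x,y_1,y_2,y_3$ are independent on $\ell_+$, hence on each $\ell_\varepsilon$. So
\[
o:=(0,\lambda_1y_1,\lambda_2y_2,\lambda_3y_3)\in\X_3
\]
for all nonzero $\lambda_j$. We choose the $\lambda_j$ so that the numbers $\rho_j:=\lambda_j^{-2}$ are distinct.

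\smallskip
\emph{Step 1: the point $o$ lies on $\X_3^\circ$.}
The positive subspaces $\Lambda_+\supseteq\Pi_+$ form a $\PP^1$, and each isotropic line in the $4$-dimensional space $\Pi_+^\perp/\Pi_+$ lies in exactly one of them. Take $\Lambda_+$ general, and let $\Lambda\in T$ consist of its four translates. Then $V=V_0\oplus V_1\oplus V_2\oplus V_3$, where $V_0$ is invariant and $V_j$ has character $\chi_j$.

The invariant part of $Y$ restricts isomorphically to the maximal isotropic subspace $\bigoplus z_j\langle u_j,v_j\rangle$ of $\Hom(\ell_+,W)$. This subspace is not positive, so it meets $\Lambda_+$ in odd dimension. By (4.3.2) it meets $\Pi_+$ only in $\C x$, since the $s_j$ are distinct. So it meets $\Pi_+^\perp$ in dimension $3$, and this intersection lies in at most one $\Lambda_+$. Thus $V_0=\C x$.

Next let $w\in V_2$ satisfy $[y_1,w]=0$. Write
\[
w|_{\ell_0}=\phi u_2+\psi v_2,\qquad we_2=0,\qquad we_3=au_1+bv_1,\qquad we_1=cu_3+dv_3,
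\]
with $\phi,\psi\in\ell_0^\vee$. The equation $[y_1,w]=0$ says that
\[
s_1\psi-\phi=az_1,\qquad c=s_1d.
\]
The equations $[y_2,w](r_0)=[x,w](r_2)=[y_3,w](r_1)=0$ express that $w|_{\ell_+}\in\Pi_+^\perp$. They say that
\[
\phi=\kappa z_2\ \ (\kappa\in\C),\qquad b=d+\psi(n_2),\qquad(s_3\psi-\phi)(n_1)+c+s_3b-a=0.
\]
Since $s_1(s_1+s_3)\ne0$, the solutions of all these equations form a plane with coordinates $a,\kappa$. On this plane $q(w|_{\ell_+})=(\phi\wedge\psi)(r_0)$ is a nonzero multiple of $a\kappa$. So the plane embeds in $\Pi_+^\perp/\Pi_+$ and contains only two isotropic lines. The general $\Lambda_+$ contains neither of them. Hence $w=0$.

By symmetry, for $\{j,k,l\}=\{1,2,3\}$ the map $[y_j,\cdot]$ embeds $V_k$ in the $\chi_l$-eigenspace of $R^\perp$. Since $\dim V\ge7$, we get $\dim V=7$, and all these maps are bijective. Also $[y_j,x]\ne0$. Therefore $R^\perp/[y_j,V]$ is a line of character $\chi_j$, and
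\[
R^\perp\longrightarrow\bigoplus_{j=1}^3R^\perp/[y_j,V]
\]
is surjective. This says that the equations $y_j^*\omega=\alpha$ on $R^\perp\times V^3$ have independent differentials at $o$. Near $\Lambda$ the spaces $V$ form a vector bundle on $T$. So the scheme defined by these equations is smooth over $T$ at $(\Lambda,o)$. Good summands are dense in $T$, so $(\Lambda,o)$ lies in the closure of $\Y_3$. Thus $o\in\X_3^\circ$.

\smallskip
\emph{Step 2: the system (4.2.3) has maximal rank at $o$.}
It consists of $30+12$ equations in $6+45$ unknowns. So we must show that its solutions form a space of dimension $9$. Writing the unknowns as $\alpha$ and $\lambda_jw_j$, with $w_j\in\Hom(N,U_0)$, the system becomes
\[
[w_j,y_j'']=\rho_j\alpha,\qquad[w_j,y_k'']+[y_j'',w_k]\in R^\perp. \tag{4.3.3}
\]
It splits into four parts, in which $\alpha$ has character $\chi$ and $w_j$ has character $\chi\chi_j$.

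Let $\chi$ be trivial. Then $\alpha=0$, and the first equations say that $w_j=\sigma_jy_j''$, where $\sigma_jv_k=\sigma_{jk}u_k$. The other equations say that the vectors $\sigma_1-\sigma_2$, $\sigma_2-\sigma_3$, $\sigma_3-\sigma_1$ of $\C^3$ are orthogonal to $(1,1,-1)$, $(-1,1,1)$, $(1,-1,1)$ respectively. These three conditions are independent, so the solutions form a space of dimension $6$.

Let $\chi=\chi_1$. Then $w_1|_{\ell_0}=0$ and $w_1e_j=d_ju_j$. For $\{j,k\}=\{2,3\}$ we have
\[
w_j|_{\ell_0}=\phi_ju_k,\qquad w_je_1=g_ju_j,\qquad w_je_j=h_ju_1,\qquad w_je_k=0.
\]
The first equations of (4.3.3) and $\alpha(r_1)=0$ say that, for some scalar $\tau$,
\begin{gather*}
\alpha(e_1\wedge\cdot)|_{\ell_0}=-\tau z_1,\qquad\alpha(e_2\wedge e_3)=0,\\
d_1=\rho_1\tau,\qquad d_2=d_3,\qquad\phi_j=\rho_j\tau z_1-g_jz_j,\qquad h_j=0.
\end{gather*}
The equations for the pairs $(1,2)$, $(1,3)$, $(2,3)$, evaluated on $r_2$, $r_3$, $r_0$, become
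\[
g_2=d_2+(\rho_2-\rho_1)\tau,\qquad g_3=d_2+(\rho_3-\rho_1)\tau,\qquad g_2+\rho_2\tau=g_3+\rho_3\tau.
\]
Hence $2(\rho_2-\rho_3)\tau=0$. So $\tau=0$, and only $d_2$ is free. The cases $\chi_2,\chi_3$ are symmetric. The total dimension is $6+3=9$.

So $\X_3\to(Y'')^3$ is smooth at $o$. There is then only one component of $\X_3$ through $o$, and it dominates $(Y'')^3$. By Step 1 it is $\X_3^\circ$.
\end{proof}

We can now complete the proof of the Main Theorem.

\begin{statement}{Main Theorem for $6\le n\le8$}
The moduli space $\M_{12,n}$ is rational for $6\le n\le8$.
\end{statement}

\begin{proof}
By Proposition 4.3.1, $\X_m^\circ$ is birational to the vector bundle $\mathcal F$ of solutions of (4.2.3) over a dense open subset of $(Y'')^m$. The group $G_1$ acts on its fibres by
\[
(\alpha,y_j')\longmapsto(\lambda\alpha,\ \lambda y_j'+\sigma y_j'').
\]
So $\X_m^\circ/G_1$ is birational to the projectivization of the $\Delta$-equivariant vector bundle $\mathcal F/S^2U_0$. The diagonalizable group $\Delta$ acts linearly and generically freely on $(Y'')^m$. By (Q2) and (Q3), the quotient $\X_m^\circ/(G_1\times\Delta)$ is rational.

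At the general point of $\X_m^\circ$ we have $\alpha\ne0$, and each $y_j''$ is surjective. Hence $G_1\times\Delta$ acts generically freely on $\X_m^\circ$. The bundles $\Pi_\varepsilon^\perp/\Pi_\varepsilon$ are equivariant, and their quadratic forms are invariant up to a character. Each of them generically has an invariant maximal isotropic subbundle, namely the image of $\Pi_\varepsilon^\perp\cap\Hom(\ell_\varepsilon,U_0)$. By (Q3) they descend to split quadratic spaces over the function field of $\X_m^\circ/(G_1\times\Delta)$.

The generic fibre of $\Y_m/(G_1\times\Delta)$ over this field is therefore a product of four split orthogonal Grassmannians, which is rational. So $\Y_m/(G_1\times\Delta)$ is rational, and by Lemma 4.2.1 so is $\M_{12,5+m}$.
\end{proof}

\end{document}
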